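# Minor Testing and Disjoint-Paths Logic in Near-Diameter Time in the CONGEST Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every fixed graph $H$, a network with $n$ nodes and diameter $D$ can decide whether it contains $H$ as a minor in $D\log^{O(1)}n$ rounds of the CONGEST model. The algorithm is deterministic and assumes nothing about the network. Hence every minor-closed property can be decided in time that is optimal up to logarithmic factors. Such bounds were known for planarity and for classes of bounded treewidth. The result follows from a distributed meta-theorem: first-order logic with disjoint paths predicates can be model-checked within the same bound on every proper minor-closed class. We use the annotated irrelevant vertex technique of Golovach, Stamoulis, and Thilikos to show that a linear number of constant-size parts of the network can be shrunk simultaneously.

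## 1 Introduction

A communication network is a graph, and a basic task for its nodes is to find out what kind of graph it is. In the CONGEST model they work in synchronous rounds and may send $O(\log n)$ bits over each edge per round. For a global property, the best one can hope for is a number of rounds close to the diameter $D$, since this is needed already to tell a long path from a long cycle. On general networks the target is often out of reach. Many simple problems need $\widetilde\Omega(\sqrt n)$ rounds even when $D$ is logarithmic [DHK+12].

Throughout, $\widetilde O(\cdot)$ hides a factor $\log^{O(1)}n$ with an absolute exponent, and a constant that depends on the fixed graphs and sentences in the statement.

### 1.1 Excluded minors in distributed computing

The $\sqrt n$ barrier disappears for many problems when the network excludes a minor. Low-congestion shortcuts then give $\widetilde O(D)$-round algorithms for minimum spanning trees, minimum cuts, and more [GH21, GZ22]. These algorithms take the exclusion as a promise. Checking the promise is the distributed form of a central problem of the Graph Minors series.

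> **$H$-Minor Testing**
> *Input:* the network $G$, where each node knows its incident edges.
> *Question:* is $H$ a minor of $G$?

Sequentially, the problem can be solved in cubic time [RS95], and in fact in almost-linear time [KPS24]. In CONGEST there is a trivial bound of $O(n)$ rounds: either $G$ has so many edges that the answer is positive, or one node can collect all of $G$.

Near-diameter bounds are known in special cases. Ghaffari and Haeupler [GH16] test planarity in $O(D\log n)$ rounds. Bounded treewidth is handled in $\widetilde O(D)$ rounds by Li [Li18] and by Jauregui, Li, Montealegre, and Todinca [JLMT25], which covers planar $H$. For other minor-closed properties, the fast algorithms we know of are property testers, which only have to reject networks that are far from the property [CS22, Tri26]. To our knowledge, no exact algorithm with $o(n)$ rounds on networks of small diameter was known for $H=K_6$, or for embeddability in the torus.

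### 1.2 Distributed meta-theorems

A distributed meta-theorem bounds the number of rounds for all properties of a logic on a class of networks. Such theorems are known for monadic second-order logic under bounded treedepth [FFM+24] and bounded treewidth [JLMT25], and for first-order logic under bounded expansion [BFF+]. None of them covers the exclusion of a non-planar minor on networks of large treewidth.

A logic that does express minor exclusion is FOL+DP, which adds disjoint paths predicates to first-order logic [SSV22]. Golovach, Stamoulis, and Thilikos [GST23] proved that it can be model-checked sequentially in quadratic time on proper minor-closed classes.

**Our results.** We settle the round complexity of minor testing up to logarithmic factors.

**Theorem 1.** *For every graph $H$, there is a deterministic CONGEST algorithm that solves $H$-Minor Testing on all networks in $\widetilde O(D)$ rounds. Consequently, membership in any minor-closed class can be decided in $\widetilde O(D)$ rounds.*

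This applies, for instance, to embeddability in any fixed surface, to linkless embeddability, and to being at most $k$ vertex deletions away from a fixed minor-closed class. Theorem 1 is a consequence of the following meta-theorem.

**Theorem 2.** *For every $h$ and every FOL+DP sentence $\varphi$, there is a deterministic CONGEST algorithm that runs in $\widetilde O(D)$ rounds on every vertex-colored network $G$ and either decides whether $G\models\varphi$ or correctly reports that $K_h$ is a minor of $G$.*

So, on networks excluding a minor and for fixed parameters, $\widetilde O(D)$ rounds suffice for Disjoint Paths, Topological Minor Containment, Cyclability, and the other FOL+DP-definable problems in [GST23, Appendix A].

The same algorithm works when the graph of interest is only a part of the network.

**Theorem 3.** *For every graph $H$, there is a deterministic CONGEST algorithm that, given any network with a set of marked edges, decides in $\widetilde O(D+\sqrt n)$ rounds whether the marked subgraph contains $H$ as a minor.*

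Here the term $\sqrt n$ is necessary already for $H=K_3$, by the lower bound for cycle containment in [DHK+12].

### 1.3 The irrelevant vertex technique

The key idea of [GST23] is to give every quantifier its own range, called an *annotation*, and to compare the vertices of a flat wall by finitely many partial signatures. A few representatives of each signature can stand in for all other vertices. An area of the wall can then be dropped from all ranges, and a vertex in that area can be deleted. The feature that matters for us is *exchangeability*: the modification is chosen by looking only at the wall and its apices, and it is correct whatever is attached outside.

In [GST23] this step is repeated a linear number of times, each time after a global search for a wall. A network cannot afford that. We use the step only in the analysis, to show that a subgraph much larger than its boundary can always be replaced by a smaller *minor of itself*. The nodes never look for a wall. They only look up constant-size subgraphs in a finite table.

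Several other ideas come from earlier work.

- Deciding a property by repeated local replacement is graph reduction [ACPS93]. Bodlaender and Hagerup [BH98] applied many replacements in parallel on graphs of bounded treewidth.
- The proof of Lemma 3 follows the bound of Baste, Sau, and Thilikos [BST23] on the size of representatives for minor containment. The counting in Lemma 5 is of the kind used in meta-kernelization [BFL+16].
- Irrelevant vertices were removed in large batches on surfaces in [GKST25].
- Cutting minor-free networks into small clusters is a standard tool for distributed approximation [CHW08]. Computing on a contracted network by aggregation is the approach of [GZ22].

**Organization of the paper.** Section 2 outlines the proof and Section 3 contains the preliminaries. Section 4 bounds the size of irreducible subgraphs. Section 5 shows that many reductions are available at once, and Section 6 carries them out in the network. The theorems are proved in Section 7. Section 8 lists open problems.

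## 2 Overview of the proof

**General scheme.** The algorithm maintains a colored minor $M$ of the network that satisfies the annotated sentence exactly when the input does. Each vertex of $M$ is simulated by a connected cluster of nodes. A phase removes a constant fraction of the vertices of $M$. After $O(\log n)$ phases, $M$ has constant size and is sent to one node.

**Why a phase makes progress.** Deleting a small fraction of the vertices of a $K_h$-minor-free graph leaves components of bounded size. A component that cannot be reduced has size linear in its neighborhood. These neighborhoods have small total size, unless many components are identical and have the same neighbors. Thus there are many reducible components or many superfluous twins.

**Three distributed difficulties.**

- The graph $M$ has to remain simulable by the network. This is why all replacements are minors.
- Twins may be connected only through vertices of huge degree, which cannot sort their neighbors. We show that serving one class of twins per vertex at a time finishes in $O(\log n)$ iterations.
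- Fast communication inside clusters is guaranteed only if the network excludes a minor, which is what we are testing. We therefore check the result of every such communication. A failed check proves that a clique minor exists.

## 3 Preliminaries

### 3.1 Basic definitions

**Graphs.** Graphs are finite and simple. A *colored graph* has a color from a fixed finite set on each vertex. A vertex set is *connected* if it is non-empty and induces a connected subgraph. We write $N(K)$ for the set of vertices outside $K$ with a neighbor in $K$. Two sets *touch* if they intersect or are joined by an edge. Treewidth is denoted by $\mathrm{tw}$.

**Sparsity.** We use the following standard facts.

**Proposition 1.** *For every $h\ge2$ there is an integer $d$, and for every $h\geq 2$ and $\varepsilon>0$ there is an integer $L$, such that every $K_h$-minor-free graph $M$ satisfies the following.*

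1. *$|E(M)|\le d|V(M)|$.*
2. *Let $S\subseteq V(M)$ and let $\mathcal K$ be a family of disjoint connected subsets of $V(M)\setminus S$. There are at most $d(|S|+1)$ distinct sets $N(K)\cap S$ with $K\in\mathcal K$. Each such set of size at least $h$ arises from fewer than $h$ members of $\mathcal K$.*
3. *There is a set of at most $\varepsilon|V(M)|$ vertices whose removal leaves components with at most $L$ vertices each.*

Item 1 is due to Mader [Mad67]. Item 3 follows by repeated use of the separator theorem [AST90], as in [LT80].

For item 2, repeatedly contract a member of $\mathcal K$ into a neighbor in $S$, as long as this creates a new edge on $S$. By item 1 this happens $O(|S|)$ times. For every remaining member, $N(K)\cap S$ is a clique in a $K_h$-minor-free graph on $S$, and there are $O(|S|+1)$ cliques by degeneracy. The last assertion holds because $K_h$ is a minor of $K_{h,h}$.

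### 3.2 Disjoint-paths logic

The logic FOL+DP is first-order logic on colored graphs with the additional atoms $\mathsf{dp}_k(x_1,y_1,\dots,x_k,y_k)$. As in [GST23], such an atom says that there are pairwise vertex-disjoint paths of length at least two joining $x_i$ to $y_i$ for $i=1,\dots,k$.

Fix $h\ge2$ and a sentence in prenex form, $\varphi=Q_1x_1\cdots Q_rx_r\,\psi$. From now on, a *constant* depends only on $h$ and $\varphi$. We add $r$ bits to each color, which specify vertex sets $R_1,\dots,R_r$. Let $\Pi$ be the class of colored graphs that satisfy
$$Q_1x_1\in R_1\ \cdots\ Q_rx_r\in R_r\ \ \psi .$$
If every $R_i$ is the whole vertex set, membership in $\Pi$ means that $\varphi$ holds. The class $\Pi$ is definable in monadic second-order logic.

### 3.3 The CONGEST model

The network $G$ is connected and its *nodes* have distinct identifiers of $O(\log n)$ bits. Local computation is free, and all nodes must learn the answer. In $O(D)$ rounds the nodes build a breadth-first search tree and learn $n$ and a 2-approximation of $D$. This tree allows them to compute a global sum or minimum in $O(D)$ rounds.

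**Represented graphs.** A colored graph $M$ is *represented* in $G$ by the following data.

- Each vertex $v$ of $M$ has a connected *cluster* $C_v\subseteq V(G)$, and the clusters are disjoint.
- Some edges of $G$ are *live*. Distinct vertices $u,v$ are adjacent in $M$ exactly when a live edge joins $C_u$ to $C_v$.
- Each cluster contains one *leader*, whose identifier is used as the identifier of the vertex.
- Each node knows its live edges and, if it lies in a cluster, the identifier and color of the corresponding vertex.

In an *aggregation*, every node of a cluster holds a value of $O(\log n)$ bits and learns the minimum of the values in its cluster.

**Proposition 2** ([HHW18, GH21]). *An aggregation can be performed deterministically in $\widetilde O(D+\sqrt n)$ rounds on every network, and in $\widetilde O(D)$ rounds on every $K_h$-minor-free network.*

All three theorems will follow from the next statement.

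**Theorem 4.** *There is a deterministic algorithm that, given a colored graph $M_0$ represented in the network, either decides whether $M_0\in\Pi$ or correctly reports that $K_h$ is a minor of $M_0$. It uses $O(\log^2n)$ aggregations and $O(D\log^2n)$ further rounds.*

## 4 Pieces and exchangeability

In this section we show that a subgraph that cannot be shrunk has size linear in its boundary (Lemma 3), and that superfluous twins can be deleted (Lemma 4).

### 4.1 Pieces and reductions

A *piece* is a pair $(P,B)$, where $P$ is a colored graph and $B\subseteq V(P)$ is its *boundary*. A *context* for it is a colored graph $C$ with $V(C)\cap V(P)=B$ that agrees with $P$ on the colors of $B$.

Two pieces $(P,B)$ and $(P',B)$, with the same colors on $B$, are *equivalent* if
$$P\cup C\in\Pi\iff P'\cup C\in\Pi$$
for every context $C$ of both. No minor is excluded from $C$. Since $\Pi$ is definable in monadic second-order logic, there are finitely many equivalence classes for each $B$ [Cou90].

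We call $(P',B)$ a *rooted minor* of $(P,B)$ if there are disjoint connected sets $\beta(v)\subseteq V(P)$, for $v\in V(P')$, such that

- $b\in\beta(b)$ for every $b\in B$, and
- $P$ has an edge between $\beta(u)$ and $\beta(v)$ for every $uv\in E(P')$.

Colors play no role in this definition.

A *reduction* of a piece is an equivalent piece that is a rooted minor of it and has fewer vertices. A piece without a reduction is *irreducible*.

### 4.2 Irreducible pieces are small

We use the flat wall terminology of [SST24], which is also presented in [GST23, Appendix B]. A *flatness pair* of a graph consists of a wall and a certificate of its flatness. The certificate includes a separation $(X,Y)$ such that $Y$ contains the wall and $X\cap Y$ lies on its perimeter. The subgraph induced by $Y$ is the *compass*. The *height* of the pair is that of the wall. *Regularity* is a technical condition that we only pass from the first of the next two statements to the second.

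**Proposition 3.** *There is a constant $a$ such that for every odd $x\ge3$ there is a number $c_1$ with the following property. If $P$ is $K_h$-minor-free, $z\geq1$, and $\mathrm{tw}(P)>c_1\sqrt z$, then there are a set $A$ of at most $a$ vertices and $z$ regular flatness pairs of $P-A$, of height $x$, with pairwise disjoint compasses.*

This combines Propositions 9, 6, and 7 in the full version of [GST23]. The first gives a regular flatness pair whose height is linear in the treewidth. The second finds $z$ subwalls of height $x$ with disjoint influences in any flat wall of height at least a constant times $x\sqrt z$. The third turns these subwalls into flatness pairs, their tilts, which are again regular.

The next statement is the irrelevant vertex theorem of Golovach, Stamoulis, and Thilikos.

**Proposition 4** ([GST23, Lemmas 2 and 9]). *For every $a$ there is an odd $x\geq3$ with the following property. Let $P$ be a colored graph, let $A$ be a set of at most $a$ vertices, and consider a regular flatness pair of $P-A$ of height $x$, with separation $(X,Y)$. Then one can change the annotation on $Y\setminus X$ and delete a vertex of $Y\setminus X$ so that the resulting colored graph $P'$ satisfies*
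$$P\cup C\in\Pi\iff P'\cup C\in\Pi$$
*for every colored graph $C$ that meets $P$ only in $X\cup A$ and agrees with $P$ on the colors of common vertices.*

To obtain this form, apply their Lemma 9 to $P[Y\cup A]$ and delete a central vertex of the subwall that it returns. The lemma preserves the signature for every structure glued along $(X\cap Y)\cup A$. We take this structure to be $(P-(Y\setminus X))\cup C$, which also carries the annotation of the glued vertices. Equal signatures give the same truth value to the annotated sentence.

**Lemma 1.** *There is a constant $c_1$ such that every irreducible $K_h$-minor-free piece $(P,B)$ has $\mathrm{tw}(P)\le c_1\sqrt{|B|+1}$.*

*Proof.* Take $a$ from Proposition 3, then $x$ from Proposition 4, and then $c_1$ from Proposition 3. If the bound fails, there are $|B|+1$ flatness pairs with disjoint compasses. One of these compasses avoids $B$, so for that pair $B\subseteq X\cup A$. Proposition 4 gives an equivalent piece $(P',B)$. Its underlying graph arises from $P$ by deleting a vertex outside $B$, so it is a reduction. ∎

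**Lemma 2.** *For every $b$ there is an integer $s(b)$ such that every irreducible piece with at most $b$ boundary vertices has at most $s(b)$ vertices.*

*Proof.* Otherwise there is an infinite sequence $(P_1,B),(P_2,B),\dots$ of irreducible pieces of increasing size on a common boundary. We may assume that they are all equivalent.

For a fixed boundary, pieces are well-quasi-ordered by the rooted minor relation. This follows from [RS10]. It is the case of [PTW25, Theorem 1] in which every boundary vertex has a private color and the other vertices have none. Hence $(P_i,B)$ is a rooted minor of $(P_j,B)$ for some $i<j$. It is then a reduction of $(P_j,B)$, a contradiction. ∎

**Lemma 3.** *There is a constant $c$ such that every irreducible $K_h$-minor-free piece $(P,B)$ has at most $c(|B|+1)$ vertices.*

*Proof.* Write $m=|B|$. By Lemma 1, there is a constant $c_2$ such that $\mathrm{tw}(P)+1\le c_2\sqrt m$ whenever $m\ge1$. Choose an integer $m_0$ such that $m-6c_2\sqrt m\ge1$ for all $m\ge m_0/3$, and put $c=s(m_0)$. Pieces with $m\le m_0$ have at most $c$ vertices. It therefore suffices to prove, by induction on $m\ge m_0/3$, that
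$$|V(P)|\le c\,(m-6c_2\sqrt m).\tag{1}$$

For $m\le m_0$ this is clear. Let $m>m_0$. By the treewidth bound, $P$ has a separation $(V_1,V_2)$ of order at most $c_2\sqrt m$ such that each of $V_1\setminus V_2$ and $V_2\setminus V_1$ contains at most $2m/3$ vertices of $B$. Put
$$B_i=(B\cap V_i)\cup(V_1\cap V_2),\qquad m_i=|B_i|.$$

The piece $(P[V_1],B_1)$ is irreducible. Indeed, for every context $C$ of $(P,B)$, the graph $C\cup P[V_2]$ is a context of $(P[V_1],B_1)$. So a reduction $(P',B_1)$ would give the reduction $(P'\cup P[V_2],B)$ of $(P,B)$. The same holds for $(P[V_2],B_2)$.

We have
$$m/3\le m_i\le 2m/3+c_2\sqrt m<m,\qquad m\le m_1+m_2\le m+2c_2\sqrt m .$$
By concavity, $\sqrt{m_1}+\sqrt{m_2}\ge\sqrt{m/3}+\sqrt{2m/3}\ge\frac43\sqrt m$. The induction hypothesis gives
$$|V(P)|\le c\big(m_1+m_2-6c_2(\sqrt{m_1}+\sqrt{m_2})\big)\le c\,(m+2c_2\sqrt m-8c_2\sqrt m),$$
which is (1). ∎

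### 4.3 Twins

For a connected set $K$ in a colored graph $M$, let $P_K$ be the piece with vertex set $K\cup N(K)$, boundary $N(K)$, and all edges of $M$ that have an end in $K$. Distinct connected sets $K,K'$ are *twins* if $N(K)=N(K')$ and some color-preserving isomorphism from $P_K$ to $P_{K'}$ fixes every boundary vertex. Twins are distinct components of the graph obtained by deleting their common neighborhood.

Put $q=r+h$. The next lemma is a simple relative of the pruning rules in [LM21].

**Lemma 4.** *Let $K_1,\dots,K_m$ be pairwise twins in $M$, with common neighborhood $X$, where $|X|<h$ and $m>q$. Then $M\in\Pi$ if and only if $M-K_m\in\Pi$.*

*Proof.* Let $M'=M-K_m$. Any two of the twins can be swapped by a color-preserving automorphism of $M$ that fixes all other vertices. Say that a tuple $\bar v$ of $M$ *matches* a tuple $\bar v'$ of $M'$ if a product $\pi$ of such swaps maps $\bar v$ to $\bar v'$.

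Matching tuples of length less than $r$ can be extended on either side. A new vertex $v'$ of $M'$ is matched by $\pi^{-1}(v')$. A new vertex $v$ of $M$ is matched by $\pi(v)$, unless $\pi(v)\in K_m$. In that case we compose $\pi$ with the swap of $K_m$ and another twin that avoids $\bar v'$. Matched vertices belong to the same sets $R_i$.

By induction on the quantifiers, it remains to show that matching tuples of length $r$ satisfy the same atoms. Since $\pi$ is an automorphism, we only need to compare $M$ and $M'$ on the tuple $\bar v'$. The only non-trivial case is a $\mathsf{dp}$ atom that holds in $M$.

Take disjoint paths witnessing this atom. At most $2|X|$ of their edges meet $X$. A twin that avoids $\bar v'$ and is visited by the paths accounts for at least two of these edges. So fewer than $r+h$ twins meet $\bar v'$ or the paths, and some twin meets neither. If the paths visit $K_m$, we swap $K_m$ with that twin and obtain a witness in $M'$. ∎

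## 5 Many reductions at once

Let $\Delta$ and $L$ be constants, to be chosen in Lemma 5. A vertex of a colored graph $M$ is *light* if its degree is at most $\Delta$, and *heavy* otherwise.

**Chips.** A *chip* is a connected set $K$ of at most $L$ light vertices such that $P_K$ has a reduction.

**Leaves.** A *leaf* is the vertex set $K$ of a component of the subgraph induced by the light vertices, with $|K|\le ch$ and $|N(K)|<h$. Its identifier is the least identifier of its vertices. Leaves are partitioned into classes of twins. In each class, all leaves except the $q$ with the smallest identifiers are *spare*.

There is a constant $t$ such that at most $t$ classes have the same neighborhood. It depends on $c$, $h$, and the number of colors, but not on $\Delta$ or $L$.

**Observation 1.** *Each of the following operations turns $M$ into a colored graph $M'$ whose underlying graph is a minor of $M$, with $M'\in\Pi\iff M\in\Pi$.*

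1. *Delete all spare leaves.*
2. *Take pairwise non-touching chips and replace each of their pieces by a reduction.*

*The number of vertices drops by at least the number of leaves or chips involved.*

For the first operation, apply Lemma 4 to one spare leaf at a time. For the second, perform the replacements one at a time. A replacement keeps its boundary vertices and their colors, so it does not alter the pieces of the other chips. At each moment, the rest of the graph is a context.

**Lemma 5.** *The constants $\Delta$ and $L$, and a constant $\theta>0$, can be chosen so that the following holds. If $M$ is $K_h$-minor-free and has $\nu\ge\Delta$ vertices, then either $M$ has at least $\theta\nu$ spare leaves, or every maximal family of pairwise non-touching chips has at least $\theta\nu$ members.*

*Proof.* Given $\Delta$, take $L$ from Proposition 1(3) with $\varepsilon=\Delta^{-2}$. Let $S_1$ be the set of heavy vertices, so that $|S_1|\le2d\nu/\Delta$. Choose a set $S_2$ of at most $\nu/\Delta^2$ light vertices such that, for $S=S_1\cup S_2$, every component of $M-S$ has at most $L$ vertices.

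Call a component of $M-S$ *ordinary* if it is neither a chip nor a spare leaf. An ordinary component $K$ has an irreducible piece, so Lemma 3 gives
$$|K|\le c(|N(K)|+1).\tag{2}$$

We bound the number $p$ of ordinary components. At most $\Delta|S_2|\le\nu/\Delta$ of them have a neighbor in $S_2$. The others are components of the light subgraph. By Proposition 1(2), they have at most $d(|S_1|+1)$ distinct neighborhoods.

A neighborhood of size at least $h$ belongs to fewer than $h$ of these components. If $|N(K)|<h$, then $K$ is a leaf by (2), and it is not spare. So such a neighborhood belongs to at most $qt$ of them. Therefore
$$p\le \nu/\Delta+(h+qt)\,d\,(|S_1|+1).$$

Contracting each ordinary component and applying Proposition 1(1), we get $\sum_K|N(K)|\le d(p+|S|)$, where the sum is over ordinary components. By (2), the set $S$ and the ordinary components together have at most
$$|S|+cp+cd(p+|S|)\le c_3(\nu/\Delta+1)$$
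vertices, where $c_3$ does not depend on $\Delta$ or $L$. We fix $\Delta=\lceil4c_3\rceil$. For $\nu\ge\Delta$, the bound is then at most $\nu/2$.

It follows that at least $\nu/4$ vertices lie in spare leaves, or at least $\nu/4$ lie in components that are chips. In the first case there are at least $\nu/(4ch)$ spare leaves.

In the second case there are at least $\nu/(4L)$ disjoint chips. Each of them touches a member of any given maximal non-touching family, and one member touches at most $L(\Delta+1)$ of them. So the family has at least $\nu/(4L^2(\Delta+1))$ members. Take $\theta$ to be the smaller of the two fractions. ∎

## 6 Working on a minor of the network

Throughout this section, $M$ is a colored graph represented in $G$. It need not exclude a minor.

### 6.1 Communication between clusters

All nodes of a cluster keep the same copy of the state of its vertex. In a *step*, every vertex of $M$ broadcasts a message of $O(\log n)$ bits. Every vertex $v$ then learns the minimum of $f_v(\mu)$ over the messages $\mu$ of its neighbors. Here $f_v$ is any function with values of $O(\log n)$ bits that is determined by the state of $v$. The minimum of the empty set is $\infty$. A step costs one round on the live edges and one aggregation.

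By repeatedly asking for the least identifier larger than the previous one, every vertex learns in $\Delta+1$ steps whether it is light. Every light vertex also learns the identifiers of all its neighbors.

From then on, $\Delta$ steps let each light vertex receive the broadcast of each of its neighbors separately. Since light vertices have at most $\Delta$ neighbors, one CONGEST round on the light subgraph can be simulated in $O(1)$ steps.

In particular, in $O(1)$ steps each light vertex learns any ball of constant radius around it in the light subgraph. It also learns the identifiers and colors of the vertices in this ball and of all their neighbors in $M$. Thus it knows the chips and the leaf, if any, that contain it, together with their pieces.

### 6.2 Selecting and shrinking chips

Up to isomorphism, there are finitely many pieces with at most $L$ non-boundary vertices and at most $\Delta L$ boundary vertices. The algorithm contains a table that says which of them have a reduction, and lists one reduction with its sets $\beta(v)$ for each of those. Identifiers are used to break ties when a piece is matched against the table.

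**Lemma 6.** *A maximal family of pairwise non-touching chips can be selected in $O(\log^*n)$ steps. A representation of the graph obtained by reducing these chips can then be computed in $O(1)$ rounds.*

*Proof.* Consider the graph whose vertices are the chips, two being adjacent if they touch. Its maximum degree is constant. A chip is named by the sorted list of its identifiers and simulated by its least vertex. The simulators of touching chips are at distance at most $2L$ in the light subgraph. So a round on the graph of chips costs $O(1)$ steps, and a maximal independent set can be found in $O(\log^*n)$ such rounds [Lin92]. We make the selection known to all vertices of the selected chips.

Let $K$ be a selected chip, and let $P'$ be its reduction. For each $v\in V(P')$, merge the clusters of the vertices in $\beta(v)$. Their union is connected, because $\beta(v)$ is. If $v$ is a boundary vertex, it keeps its leader and color. Otherwise it takes the least of the old leaders and its color in $P'$. Vertices of $K$ that lie in no set $\beta(v)$ are discarded, and their nodes leave the clusters.

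A live edge that represents an edge of $P_K$ stays live exactly when it now represents an edge of $P'$.

Only nodes in clusters of $K$ change their vertex, and every affected edge has an end in such a cluster. These nodes know $P_K$ and $P'$, so they can make the changes and inform their neighbors. Different selected chips affect different nodes and edges. ∎

### 6.3 Finding the spare leaves

**Lemma 7.** *In $O(\log n)$ steps and $O(D)$ further rounds, either every leaf learns whether it is spare, or the nodes correctly conclude that $K_h$ is a minor of $M$.*

*Proof.* The *key* of a leaf $K$ consists of the sorted list of identifiers in $N(K)$ and the isomorphism type of $P_K$, with the boundary in that order. It has $O(\log n)$ bits. Two leaves are twins exactly when their keys are equal.

There are at most $t$ keys with empty neighborhood. For each of them, the $q$ smallest leaf identifiers are found by global minimum computations, in $O(D)$ rounds altogether.

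All other leaves are initially *pending*. We repeat the following iteration, which takes $O(1)$ steps.

1. Every heavy vertex adjacent to a pending leaf finds the smallest key among the pending leaves adjacent to it.
2. It finds the $q$ smallest identifiers of adjacent leaves with this key, or all of them if there are fewer. It broadcasts the key and these identifiers.
3. Every pending leaf that hears its own key determines whether it is spare and stops being pending.

A vertex adjacent to one leaf of a class is adjacent to all of them. So each class that is announced is resolved completely and correctly.

Suppose that $M$ is $K_h$-minor-free. Let $p\geq1$ classes be pending, and let $X$ be the union of their neighborhoods. By Proposition 1(2), $p\le td(|X|+1)\le2td|X|$. Every vertex of $X$ announces a pending class, and each class is announced by fewer than $h$ vertices. Thus the iteration resolves at least $|X|/h\ge p/(2tdh)$ classes.

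Consequently, no leaf is pending after $\lceil 2tdh\ln n\rceil+1$ iterations. We perform this many and then check, over the breadth-first search tree, whether a pending leaf remains. If one does, $K_h$ is a minor of $M$. ∎

### 6.4 Aggregation without a promise

The second bound of Proposition 2 says nothing about networks that contain $K_h$ as a minor. On these, the algorithm might run too long or return wrong values. The next lemma deals with both possibilities.

**Lemma 8.** *On every network, one can deterministically in $\widetilde O(D)$ rounds either perform a given aggregation correctly, or correctly conclude that $K_h$ is a minor of the network.*

*Proof.* Append to each value the identifier of the node that holds it. The resulting values $x_u$ are distinct. Run the algorithm of Proposition 2 for the number of rounds that suffices on $K_h$-minor-free networks, suppressing any message that exceeds the bandwidth. Let $y_u$ be the output of node $u$, or an arbitrary value if it has none. In $O(D)$ rounds, check the following.

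1. Adjacent nodes of the same cluster have the same output.
2. Every node $u$ of a cluster has $y_u\le x_u$.
3. The total number of cluster nodes with $y_u=x_u$ equals the number of leaders.

Correct outputs pass these tests. So if a test fails, the network contains $K_h$ as a minor.

Conversely, suppose that all tests pass. Since clusters are connected, the first test shows that the output is constant on each cluster. As the values are distinct, each cluster contains at most one node with $y_u=x_u$. By the third test, each contains exactly one. The output of a cluster is therefore one of its values, and by the second test it is the smallest. ∎

## 7 Proofs of the theorems

*Proof of Theorem 4.* Start with $M=M_0$ and repeat the following phase.

**Step 1.** Count the leaders, to obtain $\nu=|V(M)|$. If $\nu<\Delta$, then all vertices are light. They learn their neighbors, and the leaders send a description of $M$ to the root of the breadth-first search tree. The root decides whether $M\in\Pi$ and broadcasts the answer, and the algorithm stops.

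**Step 2.** Select a maximal non-touching family of chips by Lemma 6, and find the spare leaves by Lemma 7. If Lemma 7 reports a clique minor, report it and stop. Otherwise count the selected chips and the spare leaves.

**Step 3.** If there are at least $\theta\nu$ spare leaves, delete them. Otherwise, if at least $\theta\nu$ chips were selected, reduce them. If neither holds, report that $K_h$ is a minor of $M_0$ and stop.

By Observation 1, the underlying graph of $M$ is always a minor of $M_0$, and $M\in\Pi$ if and only if $M_0\in\Pi$. This holds whether or not $M_0$ excludes $K_h$. So the answer in Step 1 is correct. By Lemmas 7 and 5, a report in Step 2 or Step 3 is made only if $K_h$ is a minor of $M$, and hence of $M_0$.

Every phase that does not stop reduces $\nu$ by a factor of at least $1-\theta$, so there are $O(\log n)$ phases. Each uses $O(\log n)$ aggregations and $O(D+\log n)$ further rounds. ∎

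*Proof of Theorem 2.* Let $M_0=G$, with singleton clusters, all edges live, and $R_1=\dots=R_r=V(G)$. Run the algorithm of Theorem 4, performing every aggregation by Lemma 8. If that lemma reports a clique minor, we report it and stop. The total is $\widetilde O(D)$ rounds. ∎

*Proof of Theorem 1.* Containing $H$ as a minor is expressed by an FOL+DP sentence $\varphi_H$ [GST23, Appendix A.1]. Apply Theorem 2 to $\varphi_H$ with $h=\max\{2,|V(H)|\}$. If a $K_h$ minor is reported, then $H$ is a minor of $G$ as well. For the second assertion, test each of the finitely many excluded minors of the class [RS04]. ∎

*Proof of Theorem 3.* Let $M_0$ be the marked subgraph, with singleton clusters and the marked edges live. Apply Theorem 4 to $\varphi_H$, with $h$ as above and all sets $R_i$ equal to $V(M_0)$. Perform the aggregations using the first bound of Proposition 2. ∎

**Finding witnesses.** Theorem 4 allows any initial annotation. If a true sentence begins with existential quantifiers, we can restrict $R_1$ to the nodes whose identifier is below a threshold and find a witness by binary search. We then fix this witness and continue with the next quantifier. This costs $O(\log n)$ runs. For example, for a fixed proper minor-closed class and a fixed $k$, any network can find in $\widetilde O(D)$ rounds a set of at most $k$ nodes whose deletion puts it in the class, if such a set exists.

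## 8 Conclusions and open problems

We showed that every minor-closed property of a network can be decided in near-diameter time, and that the same holds for all FOL+DP properties of networks that exclude a minor.

### 8.1 Open problems

Theorem 2 solves Disjoint Paths, for a fixed number of terminals, only on networks that exclude a minor. For minor testing, a large clique minor settles the question. For Disjoint Paths it does not, and the round complexity on general networks remains open.

Our algorithm decides whether the network embeds in a fixed surface, but it does not produce an embedding, as [GH16] does for the plane. It would be interesting to construct one by undoing the reductions. We also ask whether $O(D+\log^{O(1)}n)$ rounds suffice in Theorem 1.

### 8.2 Limitations

The constants and the table of reductions rest on Lemma 2, which uses well-quasi-ordering. We prove that an algorithm exists for each $h$ and $\varphi$, and we give no explicit bound on how its running time depends on them.

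Some restriction on the network is necessary in Theorem 2. Detecting a 4-cycle is a first-order property, and it requires $\widetilde\Omega(\sqrt n)$ rounds on general networks because of limited bandwidth [DKO14].

## References

[ACPS93] S. Arnborg, B. Courcelle, A. Proskurowski, D. Seese. An algebraic theory of graph reduction. *J. ACM*, 1993.

[AST90] N. Alon, P. Seymour, R. Thomas. A separator theorem for nonplanar graphs. *J. Amer. Math. Soc.*, 1990.

[BFF+] L. Blin, F. V. Fomin, P. Fraigniaud, S. Gay, P. A. Golovach, P. Montealegre, I. Rapaport, I. Todinca. What can be computed locally revisited: first-order logic on sparse graphs in distributed computing. arXiv preprint.

[BFL+16] H. L. Bodlaender, F. V. Fomin, D. Lokshtanov, E. Penninkx, S. Saurabh, D. M. Thilikos. (Meta) kernelization. *J. ACM*, 2016.

[BH98] H. L. Bodlaender, T. Hagerup. Parallel algorithms with optimal speedup for bounded treewidth. *SIAM J. Comput.*, 1998.

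[BST23] J. Baste, I. Sau, D. M. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. *SIAM J. Comput.*, 2023.

[CHW08] A. Czygrinow, M. Hańćkowiak, W. Wawrzyniak. Fast distributed approximations in planar graphs. *DISC*, 2008.

[Cou90] B. Courcelle. The monadic second-order logic of graphs. I. Recognizable sets of finite graphs. *Inform. and Comput.*, 1990.

[CS22] Y.-J. Chang, H.-H. Su. Narrowing the LOCAL–CONGEST gaps in sparse networks via expander decompositions. *PODC*, 2022.

[DHK+12] A. Das Sarma, S. Holzer, L. Kor, A. Korman, D. Nanongkai, G. Pandurangan, D. Peleg, R. Wattenhofer. Distributed verification and hardness of distributed approximation. *SIAM J. Comput.*, 2012.

[DKO14] A. Drucker, F. Kuhn, R. Oshman. On the power of the congested clique model. *PODC*, 2014.

[FFM+24] F. V. Fomin, P. Fraigniaud, P. Montealegre, I. Rapaport, I. Todinca. Distributed model checking on graphs of bounded treedepth. *DISC*, 2024.

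[GH16] M. Ghaffari, B. Haeupler. Distributed algorithms for planar networks I: planar embedding. *PODC*, 2016.

[GH21] M. Ghaffari, B. Haeupler. Low-congestion shortcuts for graphs excluding dense minors. *PODC*, 2021.

[GKST25] P. A. Golovach, S. G. Kolliopoulos, G. Stamoulis, D. M. Thilikos. Finding irrelevant vertices in linear time on bounded-genus graphs. *SODA*, 2025. arXiv:1907.05940.

[GST23] P. A. Golovach, G. Stamoulis, D. M. Thilikos. Model-checking for first-order logic with disjoint paths predicates in proper minor-closed graph classes. *SODA*, 2023. Numbering refers to the full version on arXiv.

[GZ22] M. Ghaffari, G. Zuzic. Universally-optimal distributed exact min-cut. *PODC*, 2022.

[HHW18] B. Haeupler, D. E. Hershkowitz, D. Wajc. Round- and message-optimal distributed graph algorithms. *PODC*, 2018.

[JLMT25] B. Jauregui, J. Li, P. Montealegre, I. Todinca. Distributed treewidth computation and Courcelle's theorem in the CONGEST model. Preprint, 2025.

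[KPS24] T. Korhonen, M. Pilipczuk, G. Stamoulis. Minor containment and disjoint paths in almost-linear time. *FOCS*, 2024. arXiv:2404.03958.

[Li18] J. Li. Distributed treewidth computation. arXiv preprint, 2018.

[Lin92] N. Linial. Locality in distributed graph algorithms. *SIAM J. Comput.*, 1992.

[LM21] M. Lampis, V. Mitsou. Fine-grained meta-theorems for vertex integrity. *ISAAC*, 2021.

[LT80] R. J. Lipton, R. E. Tarjan. Applications of a planar separator theorem. *SIAM J. Comput.*, 1980.

[Mad67] W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. *Math. Ann.*, 1967.

[PTW25] E. Protopapas, D. M. Thilikos, S. Wiederrecht. Colorful minors. arXiv:2507.10467.

[RS95] N. Robertson, P. D. Seymour. Graph minors. XIII. The disjoint paths problem. *J. Combin. Theory Ser. B*, 1995.

[RS04] N. Robertson, P. D. Seymour. Graph minors. XX. Wagner's conjecture. *J. Combin. Theory Ser. B*, 2004.

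[RS10] N. Robertson, P. D. Seymour. Graph minors. XXIII. Nash-Williams' immersion conjecture. *J. Combin. Theory Ser. B*, 2010.

[SST24] I. Sau, G. Stamoulis, D. M. Thilikos. A more accurate view of the Flat Wall Theorem. *J. Graph Theory*, 2024.

[SSV22] N. Schirrmacher, S. Siebertz, A. Vigny. First-order logic with connectivity operators. *CSL*, 2022.

[Tri26] A complexity trichotomy for distributed testing of minor-closed properties in bounded-degree networks. arXiv:2612.07910.
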